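\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\IP}{\mathbf P}
\newcommand{\IE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TV}{\mathbb A}
\newcommand{\ann}{\mathcal A}
\newcommand{\con}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\CR}{CR}

\title{The critical XOR-Ising model and level lines of the free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The XOR-Ising model is the pointwise product of two independent Ising configurations. Consider this model at criticality on square lattice approximations of a Jordan domain. We prove Wilson's conjecture that its interfaces converge to level lines of the Gaussian free field, spaced $\sqrt2$ times further apart than those forming $\mathrm{CLE}_4$. For plus boundary conditions, the loops surrounding any finite set of points converge jointly as curves, and the boundary cluster converges to a set of dimension $\frac12+\sqrt2$. For free boundary conditions, the exploration path converges to $\mathrm{SLE}_4(-1;-1)$. The proof rests on the correspondence between double random currents and alternating flows, and on the total positivity of boundary correlations, both due to Lis.
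\end{abstract}

\maketitle

\section{Introduction}

The interfaces of the critical Ising model on the square lattice converge to $\mathrm{SLE}_3$ and $\mathrm{CLE}_3$ \cite{CDHKS,BH}. The product of two independent copies of the model is known as the XOR-Ising model. Its contours are the symmetric difference of two Ising contour configurations. The way they connect depends on what happens at the lattice scale wherever the two configurations meet, so the results for one copy do not give their scaling limit.

The Gaussian free field is not a function, but Schramm and Sheffield \cite{SS1,SS2} showed that it has level lines. They are variants of $\mathrm{SLE}_4$, and the field jumps across them by a constant $2\lambda$. In 2011 Wilson \cite{Wilson} conjectured, on the basis of simulations, that the critical XOR-Ising interfaces converge to level lines whose heights are $2\sqrt2\lambda$ apart. In this article we prove this for the square lattice.

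Several related objects are known to converge. Building on the bosonization identities of Dub\'edat \cite{Dub}, Boutillier and de Tili\`ere \cite{BdT} realized the XOR-Ising loops as the contours of a dimer height function that converges to the free field as a distribution. Lis \cite{Lis} related double random currents to alternating flows, and Duminil-Copin and Lis \cite{DL} used this to read the height function off the clusters of the current. Duminil-Copin, Lis and Qian \cite{DLQ1,DLQ2} then found the scaling limit of the boundaries of these clusters, which is the result closest to ours. More recently, Alcalde L\'opez and Sep\'ulveda \cite{AlS} obtained an excursion decomposition of the XOR-Ising field, and Alcalde L\'opez, Heeney and Lis \cite{AHL} coupled the Ising magnetization with the free field. An XOR-Ising interface runs through the inside of a current cluster and is not one of its boundaries. To our knowledge, the convergence of the interfaces themselves has remained open.

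We use the ideas of \cite{Lis} in two places. First, the count of alternating flows with sources bounds a dimer coupling function by an Ising correlation. This shows that the mean height stays harmonic under arbitrary conditioning away from the point of observation. Second, total positivity of boundary correlations closes a second moment estimate, which gives crossing bounds up to an arbitrarily rough boundary.

The general plan is that of Schramm and Sheffield \cite{SS1} for the discrete Gaussian free field: one shows that the mean height next to an interface tends to a constant, and identifies the limit by a martingale argument. We obtain the constant by a different method. We attach a small independent loop to the interface, and observe that Fatou's theorem forces the two to carry the same boundary value.

The main results are stated in the next section. Section~\ref{sec:currents} introduces the height function, and Section~\ref{sec:barriers} contains the crossing estimates. Section~\ref{sec:local} shows that discrete explorations converge to local sets, and Section~\ref{sec:gap} establishes the height gap. The proofs are completed in Section~\ref{sec:proofs}.

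\section{Main results}

Let $D$ be a bounded Jordan domain. Take simple closed paths in $2\delta\Z^2$ that converge to $\partial D$ as curves when $\delta\to0$, and let $G_\delta$ be the part of $\delta\Z^2$ on and inside the path. Convergence as curves always means uniform convergence up to reparametrization.

Let $\sigma,\sigma'$ be independent Ising configurations with the critical coupling $J=\frac12\log(1+\sqrt2)$, and let $\tau=\sigma\sigma'$. For \emph{free} boundary conditions the spins live on the vertices of $G_\delta$. For \emph{plus} boundary conditions they live on its bounded faces, and both equal $+1$ on all other squares.

Contours on the square lattice may have vertices of degree four, and we resolve them in a way that does not favour either sign. Triangulate the lattice carrying the spins by the north-east diagonals. The \emph{cell} of a site is the hexagon spanned by the barycentres of the six triangles around it. A \emph{cluster} of $\tau$ is a maximal connected union of cells of one sign. The \emph{interfaces} are the disjoint simple curves that separate cells of opposite signs.

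Let $h$ be the Gaussian free field (GFF) in $D$ with zero boundary values and covariance $\sim-\frac1{2\pi}\log|z-w|$. Let $\lambda=\sqrt{\pi/8}$, so that $2\sqrt2\lambda=\sqrt\pi$. For $a,b>0$ with $a+b\ge2\lambda$, the \emph{two-valued set} $\TV_{-a,b}$ is the set, built from level lines and determined by $h$, such that $h$ has boundary value $-a$ or $b$ in each component of its complement \cite{ASW}. The boundaries of these components are its \emph{loops}.

Say that a loop has level $u$ and sign $s=\pm1$ if its inner boundary value is $u+s\lambda$. Its \emph{children} are the loops of the two-valued set inside it with values
\begin{equation}\label{eq:children}
u-s\lambda\qquad\text{and}\qquad u+2\sqrt2s\lambda+s\lambda .
\end{equation}
They have level $u$ and sign $-s$, or level $u+2\sqrt2s\lambda$ and sign $s$. Take as the first generation the loops of
\[
\TV_{-(1+\sqrt2)\lambda,\,(1+\sqrt2)\lambda},
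\]
which have level $\pm\sqrt2\lambda$ and sign $\pm1$. Together with their descendants, they are the level loops of $h$ at heights $\sqrt2\lambda+2\sqrt2\lambda\Z$. Let $\ell^n(z)$ be the loop of generation $n$ around $z$, and let $K^n$ be the complement in $\overline D$ of the interiors of all loops of generation $n$. Define $\ell^n_\delta(z)$ and $K^n_\delta$ in the same way from the nested interfaces of $\tau$.

\begin{theorem}[Wilson's conjecture]\label{thm:plus}
Consider plus boundary conditions. As $\delta\to0$, the loops $\ell^n_\delta(z)$ converge in law to $\ell^n(z)$ as curves, and the sets $K^n_\delta$ converge in law to $K^n$ in the Hausdorff metric. The convergence holds jointly for all $n$ and any countable set of points $z\in D$, and jointly with the convergence of the height function of Section~\ref{sec:currents} to $h/\sqrt\pi$.
\end{theorem}

Known properties of two-valued sets \cite{ASW,SSV} give the following, where $\CR$ denotes the conformal radius.

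\begin{corollary}
The scaling limit of the boundary cluster is conformally invariant and has Hausdorff dimension $\frac12+\sqrt2$. If $O_\delta$ is the interior of $\ell^1_\delta(z)$, then $\log(\CR(D,z)/\CR(O_\delta,z))$ converges in law to the first time at which a standard Brownian motion reaches $\pm(1+\sqrt2)\pi/2$.
\end{corollary}

With free boundary conditions some interfaces end on the boundary, and we call them \emph{arcs}. Fix two boundary points $a,b$. Add fictitious $+$ cells along one of the two parts of the boundary between them, and fictitious $-$ cells along the other, without changing the measure. The \emph{exploration path} $\gamma^{a,b}_\delta$ is the resulting interface from $a$ to $b$.

\begin{theorem}\label{thm:free}
Consider free boundary conditions. Jointly with the height function, the union of the arcs and the boundary converges in law to $\TV_{-\lambda,\lambda}$, and $\gamma^{a,b}_\delta$ converges as a curve to the zero level line of $h$ between $a$ and $b$. In particular, $\gamma^{a,b}_\delta$ converges to $\mathrm{SLE}_4(-1;-1)$.
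\end{theorem}

\begin{remark}
Theorem~\ref{thm:plus} describes the loops through the points that they surround. It makes no statement about hypothetical loops of macroscopic diameter and vanishing inradius.
\end{remark}

Below, $c,C,\alpha$ are positive absolute constants that may change from line to line, and $\ann(z;r,R)$ is the annulus $\{r<|w-z|<R\}$. We write $\epsilon(t)$ for a universal function that tends to $0$ as $t\to\infty$.

\section{Random currents and height functions}\label{sec:currents}

Let $G=(V,E)$ be a finite plane graph, not necessarily connected. A \emph{height function} $H$ assigns half-integers to vertices and integers to faces, vanishes on the outer face, and satisfies $H(v)-H(f)=\pm\frac12$ at every corner $(v,f)$. An edge is \emph{odd} if its two faces have different heights. It is \emph{flat} if its faces have equal heights and so do its endpoints. We sample $H$ with probability proportional to $\sqrt2^{\,\#\text{flat edges}}$, and set
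\[
\tau=\sin\pi H\ \text{ on vertices},\qquad \tau^\dagger=\cos\pi H\ \text{ on faces}.
\]
Attach independent uniform variables $t_e\in[0,1]$ to the edges. Let $\omega_1$ be the set of odd edges, let $\omega_2$ be the set of flat edges with $t_e<1-1/\sqrt2$, and let $\omega=\omega_1\cup\omega_2$. Let $\xi\supseteq\omega$ consist of the odd edges and the flat edges with $t_e<1/\sqrt2$. The construction is self-dual, and the complement of $\xi$ plays the role of $\omega$ on the dual graph. We write $k(\cdot)$ for the number of clusters, isolated vertices included, and $x_c=\sqrt2-1$.

The next two lemmas are known \cite{Lis,DL,Lis2,GP,GL}. We include their short proofs.

\begin{lemma}\label{lem:coupling}
\begin{enumerate}
\item The pair $(\omega_1,\omega_2)$ has the law of the odd and even edges of the sourceless double random current. Given this pair, $H=\sum_{\mathcal C}\eps_{\mathcal C}n_{\mathcal C}$, where the sum is over the clusters of $\omega$ and the $\eps_{\mathcal C}$ are independent fair signs. The function $n_{\mathcal C}$ takes values in $\{0,\frac12,1\}$ and vanishes at sites that $\mathcal C$ neither contains nor surrounds.
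\item Assign independent fair signs $\sigma$ to the clusters of $\xi$, and let $\sigma'=\sigma\tau$. Then $\sigma,\sigma'$ are independent critical Ising configurations. Given them, $\xi$ contains independently, with probability $1-x_c^2$, each edge on which both are constant.
\item Let $W\subset V$. Condition on $\tau,\omega_1,\omega_2$ outside $W$ and on no edge of $\omega$ leaving $W$. Then $(\tau,\omega_1,\omega_2,\xi)$ inside $W$ follows the model on the graph induced by $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H(v)-H(f)=\frac12\tau_v\tau^\dagger_f$, height functions correspond to pairs $(\tau,\tau^\dagger)$ that never both change across one edge. As $\sqrt2=1+x_c$, a triple $(\tau,\omega_1,\omega_2)$ has weight $x_c^{|\omega_2|}$, subject to $\omega_1$ being an even subgraph and $\tau$ being constant on the clusters of $\omega$. This gives (3). The two values of $\tau$ on a cluster are its two alternating orientations in the sense of \cite{Lis}, and reversing one of them reverses the increments of $H$ across that cluster.

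The weight of $(\omega_1,\omega_2)$ is therefore $2^{k(\omega)}x_c^{|\omega_2|}$. Since $1-x_c^2=2x_c$, this is proportional to the double current weight in \cite[Theorem 3.2 and Lemma 4.2]{Lis}, which proves (1). The same formula with sources gives
\begin{equation}\label{eq:sources}
\sum_{\partial\omega_1=\{v\}\triangle\{v'\}}2^{k(\omega)}x_c^{|\omega_2|}
=\langle\sigma_v\sigma_{v'}\rangle\sum_{\partial\omega_1=\emptyset}2^{k(\omega)}x_c^{|\omega_2|},
\end{equation}
where $\partial\omega_1$ is the set of vertices of odd degree.

By the dual computation and Euler's formula, $(\tau,\xi)$ has weight $2^{k(\xi)}2^{|\xi|}x_c^{j}$, where $j$ counts the edges outside $\xi$ on which $\tau$ is constant. The Ising weight $\exp(J\sigma_u\sigma_v(1+\tau_u\tau_v))$ equals $1$ if $\tau_u\ne\tau_v$, and $x_c+2\cdot\mathbf 1_{\sigma_u=\sigma_v}$ otherwise. This gives (2).
\end{proof}

On $G_\delta$, the spins $\tau$ and $\tau^\dagger$ are thus the XOR-Ising models with free and plus boundary conditions. Note also that an edge across which $\tau$ is conditioned to change can be deleted from the graph.

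Part (2) defines $(\tau,\xi)$ on any finite graph with nonnegative couplings, with $x_c$ replaced by $e^{-2J_e}$. Let $\xi^\pm$ be the part of $\xi$ on which $\tau=\pm1$. We order configurations by $(\tau,\xi^+,-\xi^-)$. To \emph{wire} a set of vertices with sign $\pm$ means to merge it into one vertex and to condition on $\tau=\pm1$ there.

\begin{lemma}\label{lem:fkg}
Condition on arbitrary values of $\tau$ on a set of vertices. Then $\tau$ satisfies the FKG lattice condition, and $(\tau,\xi^+,-\xi^-)$ is positively associated. Wiring with sign $+$ a set that contains no vertex conditioned to be $-$ increases the measure stochastically, and symmetrically for sign $-$.
\end{lemma}

\begin{proof}
The weight of $\tau$ is $Z(\{\tau=1\})Z(\{\tau=-1\})$, where $Z(W)$ is the Ising partition function with couplings $2J$ on the graph induced by $W$. By Griffiths' inequalities $\log Z$ is supermodular, which is the lattice condition. Given $\tau$, the configurations $\xi^\pm$ are independent FK-Ising configurations on $\{\tau=\pm1\}$. They are positively associated and increase with these sets, so the triple is positively associated. To wire a set, join its vertices by extra edges of small coupling, condition on the increasing event that these lie in $\xi^+$, and let the coupling tend to zero.
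\end{proof}

A \emph{lattice set} is a bounded open set $\Omega$ whose boundary is a union of sides of cells, with slits allowed. It is a \emph{domain} if it is connected and simply connected. Its graph $G(\Omega)$ consists of the vertices in $\Omega$ and the edges of $\delta\Z^2$ between them that do not cross $\partial\Omega$. A \emph{boundary cell} is a cell of $\Omega$ with a side on $\partial\Omega$. We write $\IP_\Omega$ for the model on $G(\Omega)$, and $\IP^S_\Omega$ for this model conditioned on $\tau=\pm1$ on given sets of cells $S^\pm$. We view $H$ as a function on the plane through its values on faces.

\begin{lemma}\label{lem:apriori}
Let $\delta\le r<R$.
\begin{enumerate}
\item On a graph that agrees with a subgraph of $\delta\Z^2$ in $\ann(z;r,R)$, the probability that $\xi$ crosses this annulus is at most $C(r/R)^\alpha$. More generally, on any graph, $\IP(A\con B\text{ in }\xi)\le8\langle\sigma_A\sigma_B\rangle$, where on the right each of $A$ and $B$ is merged into a vertex.
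\item If $B(z,R)\subset\Omega$, then the law of $\tau$ in $B(z,r)$, given $\tau$ outside $B(z,R)$, is within $C(r/R)^\alpha$ of the full-plane law in total variation.
\item If $B(z,2r)\subset\Omega$ and $r\ge C\delta$, then given $\tau$ outside $B(z,2r)$, a circuit of a prescribed sign goes around $\ann(z;r,1.01r)$ with probability at least $c$. Hence, if $B(z,R)\subset\Omega$, a cluster of $\tau$ crosses $\ann(z;r,R)$ with probability at most $C(r/R)^\alpha$.
\item Let $\Omega$ be a domain and $d(x)=\dist(x,\partial\Omega)+\delta$. For any vertices or faces $x,y$,
\[
0\le\IE_\Omega[H(x)H(y)]\le C\log\Big(1+\Big(\frac{d(x)}{|x-y|+\delta}\Big)^\alpha\Big).
\]
In uniformly bounded domains, integrals of $H$ against a test function are bounded in $L^4$. Using vertices instead of faces changes them by $o(1)$ in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The probability is at most twice that for $\xi^+$, which increases when $A\cup B$ is wired with sign $+$. Merging $A\cup B$ is the same as merging $A$ and $B$ separately and conditioning on $\sigma_A=\sigma_B$ and $\sigma'_A=\sigma'_B$. This event has probability at least $\frac14$, and before the conditioning $\IP(A\con B)=\langle\sigma_A\sigma_B\rangle$. The bound for annuli follows from Griffiths' inequality and the FK-Ising crossing estimates of \cite{DHN}.

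(2) This is the usual mixing estimate for $\sigma$ and $\sigma'$, which also follows from \cite{DHN}.

(3) By (1) for the dual graph, $\xi^+$ contains a circuit in an annulus of large fixed modulus with probability at least $\frac14$. In the full plane, $\xi^+$ is positively associated and has the symmetries of $\Z^2$. For such measures a lower bound on crossings of rectangles in the easy direction implies one in the hard direction \cite{KST}. Using (2), we transfer these bounds to crossings by $\tau$ of rectangles much smaller than $r$. We then combine boundedly many crossings by Lemma~\ref{lem:fkg}.

(4) By Lemma~\ref{lem:coupling}(1), the covariance is at most the expected number $N(x,y)$ of clusters of $\omega$ that contain or surround both sites. Such a cluster meets the segment from $x$ to the nearest point of $\partial\Omega$. If it does so at distance $t$ from $x$, its diameter is at least $\max(t,|x-y|)$. By (1) and Lemma~\ref{lem:coupling}(3), the number of clusters crossing $\ann(z;r,R)$ has a geometric tail with ratio $C(r/R)^\alpha$. If $d(x)\ll|x-y|$, one annulus suffices. Otherwise we use $O(\log(2+d(x)/(|x-y|+\delta)))$ annuli of large fixed modulus whose inner discs cover the segment. This also bounds $N(x,y)$ in $L^2$, and Khintchine's inequality gives the fourth moment. Finally, the corner increments of $H$ at $v$ and $v'$ are centred, with covariance at most $\IP(v\con v'\text{ in }\omega)$ in absolute value.
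\end{proof}

\section{Total positivity and barriers}\label{sec:barriers}

In this section connections refer to $\xi$, and $m_{au}=\langle\sigma_a\sigma_u\rangle=\IP(a\con u)$. Let $a,b,v,u$ lie in this cyclic order on the outer face, possibly with repetitions. Total positivity \cite[Corollary 2.2]{Lis} and the Pfaffian formula \cite{GBK} give
\begin{equation}\label{eq:tp}
m_{av}m_{bu}\le m_{au}m_{bv},\qquad
\langle\sigma_a\sigma_b\sigma_u\sigma_v\rangle\le m_{au}m_{bv}+m_{ab}m_{uv}.
\end{equation}

\begin{lemma}\label{lem:four}
We have $\IP(a\con u,\ b\con v)^2\le m_{au}m_{bv}\langle\sigma_a\sigma_b\sigma_u\sigma_v\rangle$.
\end{lemma}

\begin{proof}
On $\{a\con u\}$, condition on the open path from $a$ to $u$ that is furthest from $b$ and $v$, and on everything behind it. In the remaining graph, $\sigma$ and $\sigma'$ are independent Ising models that are constant on the path. If $X$ is the conditional mean of $\sigma_b\sigma_v$, then the conditional probability of $b\con v$ is $X$, and the conditional mean of $\tau_b\tau_v$ is $X^2$. By the Cauchy--Schwarz inequality, the left-hand side is at most
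\[
m_{au}\,\IE[\mathbf 1_{a\con u}\tau_b\tau_v]=m_{au}\,\IE[\sigma_a\sigma_u\tau_b\tau_v]
=m_{au}\langle\sigma_a\sigma_b\sigma_u\sigma_v\rangle m_{bv}.\qedhere
\]
\end{proof}

We need two facts about a connected subgraph of $\Z^2$ whose bounded faces are unit squares. Its boundary vertices are listed cyclically, once for each missing edge. By \cite[Section 4]{CDH}, $m_{au}^2$ is comparable, up to absolute constants, to the partition function of random walks from $a$ to $u$ inside the graph. Chelkak's estimates for these partition functions \cite{Che} (see also \cite[Section 3]{CDH}) then read as follows. For a boundary arc $[u,v]$ and a boundary point $a$ outside it,
\begin{equation}\label{eq:three}
\sum_{w\in[u,v]}m_{aw}^2\le C\,\frac{m_{au}m_{av}}{m_{uv}}.
\end{equation}
If the effective resistance between boundary arcs $L$ and $R$ is at most $1$, then
\begin{equation}\label{eq:first}
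Z:=\sum_{a\in L,\,u\in R}m_{au}^2\ge c.
\end{equation}
The second moment method that follows is modelled on \cite{DHN,CDH}.

\begin{lemma}\label{lem:second}
There is $\ell_0>0$ with the following property. If two boundary arcs $L,R$ of a domain $\Omega$ are at extremal distance at most $\ell_0$, then with $\IP_\Omega$-probability at least $c$ a cell touching $L$ is connected to a cell touching $R$.
\end{lemma}

\begin{proof}
We may assume that no cell touches both arcs. The graph $G(\Omega)$ can be disconnected only at a side of a cell with both endpoints on $\partial\Omega$. Such a side does not join $L$ to $R$, and for small $\ell_0$ it cannot separate them. Hence exactly one component of $G(\Omega)$ touches both arcs. Piecewise linear interpolation shows that the effective resistance between them in this component is at most $C\ell_0$, so \eqref{eq:first} holds.

Order $L$ and $R$ so that the chords $au$ and $bv$ do not cross when $a\le b$ and $u\le v$. Let
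\[
\mu(a,u)=m_{au}^2,\qquad N=\sum_{a\in L,\,u\in R}m_{au}\mathbf 1_{a\con u},
\]
so that $\IE N=Z$. If $a\con v$ and $b\con u$, then all four points are connected. Hence \eqref{eq:tp} and Lemma~\ref{lem:four} give
\[
\IE N^2\le4\sum_{a\le b,\ u\le v}\mu(a,u)\mu(b,v)\Big(1+\sqrt{\frac{m_{ab}m_{uv}}{m_{au}m_{bv}}}\Big).
\]
Fix $(a,u)$ and let $F(b,v)=\mu([a,b]\times[u,v])$. We apply in turn \eqref{eq:three}, Cauchy--Schwarz, \eqref{eq:three} again and \eqref{eq:tp}:
\[
F(b,v)\le C\sum_{w\in[a,b]}\frac{m_{wu}m_{wv}}{m_{uv}}
\le C\frac{\sqrt{m_{au}m_{bu}m_{av}m_{bv}}}{m_{ab}m_{uv}}
\le C\frac{m_{au}m_{bv}}{m_{ab}m_{uv}}.
\]
It is now enough to prove that
\begin{equation}\label{eq:energy}
\sum_{b\ge a,\ v\ge u}\mu(b,v)F(b,v)^{-1/2}\le4\sqrt Z,
\end{equation}
since then $\IE N^2\le C(Z^2+Z^{3/2})$ and $\IP(N>0)\ge c$.

Write $F(b-1,v)$, $F(b,v-1)$ and $F(b-1,v-1)$ as $p^2F$, $q^2F$ and $s^2F$, where $F=F(b,v)$. Summing the total positivity inequality $\mu(i,v)\mu(b,j)\le\mu(i,j)\mu(b,v)$ over $a\le i<b$ and $u\le j<v$ gives $pq\le s$. Therefore
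\[
\frac{\mu(b,v)}F=(1-p^2)(1-q^2)+s^2-p^2q^2\le4(1-p-q+s).
\]
Thus each term in \eqref{eq:energy} is at most four times a mixed second difference of $\sqrt F$, and the sum telescopes.
\end{proof}

A \emph{$\pm$ barrier} is a path of $\xi^\pm$ between two boundary cells, extended within these cells to the boundary. A single vertex with $\tau=\pm1$ counts as a path. A \emph{quad} is the part of a domain between two disjoint crosscuts, its \emph{ends}, each of which separates it from at least one cell. Its \emph{sides} are its two remaining boundary arcs, and its \emph{modulus} is the extremal distance between the ends. The next two lemmas also hold with the signs exchanged.

\begin{lemma}\label{lem:quad}
Let $Q$ be a quad of modulus $m$ in a domain $\Omega$, and suppose that $Q$ meets no cell of $S^-$. With $\IP^S_\Omega$-probability at least $1-Ce^{-cm}$, a $+$ barrier in $Q$ joins the two sides.
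\end{lemma}

\begin{proof}
Cut $Q$ conformally into pieces of large fixed modulus $M$, and group them into blocks of three consecutive pieces. The sides are at inner distance at least $c\delta$. Hence every curve crossing a piece has diameter at least $c\sqrt M\delta$, and rounding to cells is harmless.

By Lemma~\ref{lem:fkg}, the probability decreases if we drop the conditioning on $S^+$, and then wire with sign $-$ all cells not contained in a block. The blocks are now independent, and each is a planar graph with one wired vertex.

The probability that FK-Ising percolation crosses a quad tends to zero as the modulus grows, for any boundary conditions \cite{CDH}. So by Lemma~\ref{lem:apriori}(1), with probability at least $\frac12$ the $\omega$-cluster of the wired vertex does not reach the middle piece of a given block. Condition on this cluster. By Lemmas~\ref{lem:coupling}(3) and~\ref{lem:second}, and by symmetry of the two signs, the block then contains the required barrier with probability at least $c$.
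\end{proof}

A rough domain can branch many times inside an annulus, so the version for annuli needs a covering argument.

\begin{lemma}\label{lem:annulus}
Let $\Omega$ be a lattice set and $\ann=\ann(z;r,R)$ with $r\ge\delta$. Let $\Sigma$ be a union of simply connected components of $\Omega\cap\ann$ that meets no cell of $S^-$. With $\IP^S_\Omega$-probability at least $1-\epsilon(R/r)$, every curve in $\Sigma$ that crosses $\ann$ meets a $+$ barrier contained in $\Sigma$.
\end{lemma}

\begin{proof}
Drop the conditioning on $S^+$, and wire with sign $-$ all cells not contained in $\Sigma$. The resulting graph is planar, since $\Sigma$ contains no circuit around $z$. Divide $\ann$ into seven annuli of equal modulus. By Lemma~\ref{lem:apriori}(1), the probability that $\xi$ crosses one of them is at most $C(r/R)^\alpha$.

Condition on the $\omega$-cluster of the wired vertex. What remains is a union of domains carrying unconditioned models. It suffices to find barriers of these domains that block all crossings of the three middle annuli and meet the central one. Indeed, if $\xi$ crosses none of the seven annuli, such barriers end on $\partial\Omega$.

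We measure lengths and areas in the metric $|dw|/|w-z|$. Let $2l$ be the width of the central annulus, and cut each domain along the two boundary circles and the middle circle of this annulus. The pieces and the circular crosscuts between them form a tree, which we root arbitrarily. Consider a curve that crosses the three middle annuli, and the path in the tree between its endpoints. This path traverses at least two pieces from one circle to another, and it turns at most once with respect to the root. So for some piece $P$ it passes through the crosscut $e$ that leads from $P$ towards the root, and through a crosscut $f$ of $P$ on the opposite circle. There are finitely many such pairs $(P,f)$.

For a circular crosscut $v$ in $P$, let $a(v)$ be the area of the part of $P$ that $v$ separates from $e$, and let $a(e)$ be the area of $P$. Put $v_0=e$. Let $v_k$ be the first circular crosscut separating $e$ from $f$ at radial distance $l(1-2^{-k})$ from $e$. Since $\liminf2^ka(v_k)>0$, there is a first $k\ge1$ with $a(v_k)\ge a(v_{k-1})/16$, and then $a(v_{k-1})\le16^{1-k}a(e)$. The quad between $e$ and $v_k$ has modulus $m\ge l^24^{-k}/a(v_{k-1})$, so
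\[
m^{-2}\le256\,a(e)a(v_k)/l^4 .
\]
Choose such a crosscut for every $f$, and discard those that lie behind another one. The parts of $P$ behind the remaining crosscuts are disjoint, and the pieces have total area at most $4\pi l$. We obtain a family of quads with $\sum m^{-2}\le C/l^2$, one of which is crossed by each curve under consideration. Lemma~\ref{lem:quad} and a union bound finish the proof.
\end{proof}

For a domain $O$, let $\IP^+_O$ be $\IP_O$ conditioned on $\tau=1$ on all boundary cells, and let
\[
U_O(z)=\IE^+_O[H(z)].
\]
Let $Y(z)$ be the value of $\tau$ on the outermost circuit of $\xi$ around $z$, with $Y(z)=0$ if there is none. This is an increasing function. By the dual form of Lemma~\ref{lem:coupling}(3), given the outermost circuits, $H-\frac12Y$ vanishes outside them and is an independent height function of the dual graph inside each of them. Hence $U_O=\frac12\IE^+_OY\in[0,\frac12]$.

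\begin{lemma}\label{lem:locality}
Let $O$ be a domain.
\begin{enumerate}
\item Let $x\in\partial O$ and $\delta\le r<R$. Let $T$ be one of the two components of the complement of $\ann(x;r,R)$, and let $z\in O$ lie in the other. Let $W$ be the component of $O\setminus T$ containing $z$. Then $|U_O(z)-u(W,z)|\le\epsilon(R/r)$, where $u(W,z)\in[0,\frac12]$ depends on $O$ only through $W$.
\item Under $\IP^+_O$ we have $0\le\Cov(H(x),H(y))\le\epsilon(|x-y|/d(x))$ whenever $|x-y|\ge d(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each circular crosscut of $O$ on $\partial W$, wire with sign $+$ the cells on and behind it. Let $u(W,z)$ be the mean of $\frac12Y(z)$ after this operation. By Lemma~\ref{lem:fkg}, $U_O(z)\le u(W,z)$.

By Lemma~\ref{lem:annulus}, with probability at least $1-\epsilon(R/r)$ the point $z$ is separated from $T$ by $+$ barriers. Condition on those closest to $T$ and on everything behind them. As $O$ is simply connected, a circuit around $z$ that goes behind a barrier can be rerouted along it. So $Y(z)$ has the same law as if each barrier were wired with everything behind it. This is more wiring than in the definition of $u(W,z)$, so the conditional mean of $\frac12Y(z)$ is at least $u(W,z)$.

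(2) The contribution of $H-\frac12Y$ is bounded by Lemma~\ref{lem:apriori}(4). For $Y$, take the circle of radius $\sqrt{d(x)|x-y|}$ around the boundary point nearest to $x$, and wire with sign $+$ a crosscut on it that separates $x$ from $y$. This increases the mean of $(1+Y(x))(1+Y(y))$ and makes the two factors independent. By the proof of (1), it changes the mean of each factor by at most $\epsilon(|x-y|/d(x))$.
\end{proof}

\section{Alternating flows and local sets}\label{sec:local}

Consider uniformly bounded domains $\Omega_\delta$, each bounded by a simple curve, that converge in the Carath\'eodory sense to a simply connected domain $D$. We call the sequence \emph{Gaussian} if $\sqrt\pi H$, tested against $C_c^\infty(D)$, converges in law to the GFF in $D$. By Lemma~\ref{lem:coupling}(1), $H$ is the nesting field of \cite{DL}. The convergence theorem for this field in \cite{DLQ1} says that the sequence given by $G_\delta$ is Gaussian. This is the only scaling limit of a lattice model that we assume. From now on we fix an arbitrary Gaussian sequence, and $D$ need not be a Jordan domain.

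For an open set $B$, let $\mathcal F_B$ be generated by the values of $H$ and $t_e$ within distance $3\delta$ of the complement of $B$.

\begin{lemma}\label{lem:harmonic}
Let $B$ be a square whose concentric dilate $4B$ lies in $D$, and let $f\in C_c^\infty(B)$. Then $\IE[\int H\Delta f\mid\mathcal F_{3B}]\to0$ in $L^1$.
\end{lemma}

\begin{proof}
We use the dimer representation of \cite{Dub,BdT}. Replace every edge by a quadrilateral with edge weights $1/\sqrt2$, and join neighbouring quadrilaterals by one edge of weight $1$ for each corner. Declare the edge of the corner $(v,f')$ occupied when $H(v)-H(f')=\frac12$. Summing over the dimers inside a quadrilateral gives weight $1$ to a flat edge and $1/\sqrt2$ to any other, as required.

Given $\mathcal F_{3B}$, we thus have a dimer model on a subgraph that contains everything in $2B$. Index its black and white vertices by corners. Its Kasteleyn matrix $\mathsf K$ can be chosen to equal $I-\mathsf O$ in $2B$, where $\mathsf O$ is deterministic and has one orthogonal $2\times2$ block for each quadrilateral. The corner $\mathsf c$ is occupied with conditional probability $\mathsf K^{-1}(\mathsf c,\mathsf c)$.

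Let $\mathsf c,\mathsf c'$ be corners in $2B$ at vertices $v,v'$. We claim that
\begin{equation}\label{eq:monomer}
\IE|\mathsf K^{-1}(\mathsf c,\mathsf c')|\le\langle\sigma_v\sigma_{v'}\rangle .
\end{equation}
This is clear if $\mathsf c=\mathsf c'$. Otherwise, $|\mathsf K^{-1}(\mathsf c,\mathsf c')|$ is at most the ratio of the conditional partition functions with and without two monomers. The mean of this ratio is at most the same ratio for the whole graph. A monomer makes its corner look occupied from one of its two edges and empty from the other. Define $\omega_1$ and $\omega_2$ from the states of the corners as before. Then $\partial\omega_1=\{v\}\triangle\{v'\}$, and the state of one corner determines all states in its cluster of $\omega$. In other words, each cluster has at most two alternating orientations. Now \eqref{eq:monomer} follows from \eqref{eq:sources}.

Take two independent samples of the conditioning. Let $R$ be the difference of the two inverse matrices, and let $u$ be the difference of the two conditional means of $H$. Then $u(v)-u(f')=R(\mathsf c,\mathsf c)$ for $\mathsf c=(v,f')$. Since the blocks of $\mathsf O$ are orthogonal, $R$ solves $X=\mathsf OX$ in each variable in $2B$. This is the critical propagation equation, whose solutions correspond to s-holomorphic functions $F$ on the midpoints of edges \cite{Dub,CCK}.

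We recall two facts from \cite[Section 3]{Smi}. The function $F$ is discrete holomorphic, and hence discrete harmonic on the horizontal and on the vertical edges. Moreover, if a function has increments $X(\mathsf c)^2$ across corners, then its lattice Laplacian at a vertex is a fixed quadratic form in the differences of $F$ around that vertex.

By polarization, the lattice Laplacian of $u$ at $v$ is a linear combination of mixed differences, one in each variable, of a function that is discrete harmonic in both variables and locally bounded by $C|R|$. By the interior gradient estimate, for $v$ near $B$ it is at most $C_B\delta^2\overline R$, where $\overline R$ is the average of $|R|$ over $2B\times2B$. Summation by parts gives
\[
\Big|\sum_v\delta^2u(v)\Delta_\delta f(v)\Big|\le C_f\overline R,
\]
where $\Delta_\delta$ is the discrete approximation of $\Delta$. By \eqref{eq:monomer}, $\IE\overline R\to0$. Since $H$ is centred, the result follows from Jensen's inequality and Lemma~\ref{lem:apriori}(4).
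\end{proof}

A random closed set $K$ coupled with $h$ is a \emph{local set} if $h=h_K+h^K$, where $h_K$ is harmonic off $K$ and, given $(K,h_K)$, the field $h^K$ is a GFF in $D\setminus K$. Let $K_\delta$ be a random closed set, and let $\Theta_\delta$ be a random variable in a fixed compact metric space. We call $(K_\delta,\Theta_\delta)$ an \emph{exploration} if for every open $B$ the event $\{K_\delta\cap B=\emptyset\}$, and the value of the pair on this event, are $\mathcal F_B$-measurable.

\begin{lemma}\label{lem:local}
Let $(K_\delta,\Theta_\delta)$ be an exploration. In every subsequential limit $(h,K,\Theta)$ of $(\sqrt\pi H,K_\delta,\Theta_\delta)$, the set $K$ is local, and $h^K$ is a GFF in $D\setminus K$ given $(K,\Theta,h_K)$.
\end{lemma}

\begin{proof}
Let $B\Subset D$ be the interior of a finite union of closed dyadic squares. Let $\Psi$ be a continuous function of $(K,\Theta)$ with compact support in $\{K\cap\overline B=\emptyset\}$. By \cite[Lemma 3.9]{SS2}, it suffices to show that for $f\in H_0^1(B)$ the Dirichlet pairing $(h,f)_\nabla$ is independent of the $\sigma$-field generated by all such $\Psi$ and by $h$ outside $\overline B$.

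Let $B_t=B\cap\{\operatorname{Re}z>t\}$, and let $\mathcal G_t$ be generated by the variables $\Psi$ and by $h$ outside $\overline{B_t}$. Lemma~\ref{lem:harmonic} and a partition of unity give $\IE[(h,\varphi)_\nabla\mid\mathcal G_t]=0$ for $\varphi\in C^\infty_c(B_t)$, and hence for all $\varphi\in H^1_0(B_t)$.

Let $f_t$ be the projection of $f$ on $H^1_0(B_t)$. Then $(h,f-f_t)_\nabla$ is a $\mathcal G_t$-martingale running from $0$ to $(h,f)_\nabla$. It is also a Gaussian process with independent increments and continuous variance. So it is continuous and has deterministic quadratic variation. By L\'evy's theorem, it is independent of the initial $\sigma$-field.
\end{proof}

We will identify $h_K$ by the following observation. Given $(K,\Theta)$, the covariance of $h_K(z)$ and $h_K(w)$ is harmonic in $z$, and it equals the conditional covariance of $h$ minus the Green function of $D\setminus K$. Hence, by the maximum principle:
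\begin{equation}\label{eq:mean}
\parbox{0.82\textwidth}{if the conditional covariance of $h$ tends to zero as $z$ approaches the boundary of a component of $D\setminus K$, then on this component $h_K$ equals the conditional mean of $h$.}
\end{equation}
Bounds on conditional covariances pass to the limit by the $L^4$ estimate in Lemma~\ref{lem:apriori}(4).

\begin{corollary}\label{cor:hered}
Let $\Omega'_\delta\subset\Omega_\delta$ be random domains of the primal or dual lattice, bounded by simple curves, such that $1/\dist(z,\mathbb C\setminus\Omega_\delta')$ is tight for a fixed $z\in D$. Suppose that their complements, together with bounded variables $m_\delta$, form an exploration, given which $H-m_\delta$ is the height function of $\Omega'_\delta$. Then along a subsequence, and in a suitable coupling, $(\Omega'_\delta)$ is almost surely Gaussian.
\end{corollary}

\begin{proof}
Include in $\Theta_\delta$ the law of the height function of $\Omega_\delta'$, viewed through countably many test functions as a probability measure on $[-\infty,\infty]^{\mathbb N}$. Its limit is the conditional law of the limit of $H-m_\delta$. By Lemma~\ref{lem:local}, Lemma~\ref{lem:apriori}(4) and \eqref{eq:mean}, on the component containing $z$ this is the law of a GFF divided by $\sqrt\pi$. Now apply Skorokhod's representation theorem.
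\end{proof}

\section{The height gap}\label{sec:gap}

Fix $z\in D$. Remove from $\Omega_\delta$ all $-$ clusters that touch $\partial\Omega_\delta$, and let $O=O(\tau)$ be the component of $z$ in what remains. It may be empty. Given $O$ and the heights outside it, $\tau$ has law $\IP_O^+$ in $O$, and the conditional mean of $H$ is $\pm U_O$ up to an additive constant.

Pass to a subsequence along which $(O,U_O)$ converges in law for every rational $z$, in the Carath\'eodory and weak-$*$ topologies. By Lemma~\ref{lem:harmonic}, the limit $U$ is a bounded harmonic function on the limiting domain. The main result of this section is the analogue of the height gap lemma of \cite{SS1}.

\begin{theorem}\label{thm:gap}
There is a constant $g\ge0$, independent of $z$, such that almost surely $U\equiv g$ on the limiting domain.
\end{theorem}

\begin{proof}
Let $\beta$ be an independent Brownian motion started at $z$, and let $T_\rho$ be the first time at which it is within distance $\rho$ of $\partial O$. We write $U_O(B)$ for the average of $U_O$ over a disc $B$. Fix $\eps>0$. We use two scales $r\ll r_0$, and let first $\delta$, then $r$, and then $r_0$ tend to zero. The constants $\kappa,\eta,\Lambda,p,p'$ below depend only on $\eps$.

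\smallskip\noindent\emph{Step 1: Fatou's theorem.}
Call $(\tau,\beta)$ \emph{bad} if $B(z,r_0)\subset O$ and $|U_O(B)-U_O(B')|>\eps$ for some discs $B,B'$ of radius at least $\eta r$ that lie within hyperbolic distance $\Lambda$ in $O$ of $\beta[T_{r_0},T_r]$. Then
\begin{equation}\label{eq:fatou}
\lim_{r_0\to0}\ \sup_{r<r_0}\ \limsup_{\delta\to0}\ \IP(\text{bad})=0.
\end{equation}
Indeed, $U$ is the Poisson integral of its boundary values. Let $V(w)$ be their variance under harmonic measure from $w$. As $\beta$ approaches the boundary, $U(\beta_t)$ converges and $V(\beta_t)\to0$. By Harnack's inequality, $|U(w')-U(w)|^2\le C_\Lambda V(w)$ whenever $w'$ is within hyperbolic distance $2\Lambda$ of $w$. For fixed $r$, the relevant disc averages converge uniformly as $\delta\to0$, and \eqref{eq:fatou} follows.

Let $w=\beta(T_{10r})$, and let $x$ be the point of $\partial O$ nearest to $w$. With probability tending to one, $B(x,30r)\subset\Omega_\delta$. To see this, map $\Omega_\delta$ to the disc and let $\zeta$ be the exit point of $\beta$. By Lemma~\ref{lem:quad}, with high probability a $-$ barrier separates a small neighbourhood of $\zeta$ from $z$. So $\beta$ leaves $O$ before it enters this neighbourhood, and until then it stays, with high probability, in a compact subset of $D$. From now on we assume that
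\begin{equation}\label{eq:regular}
B(z,2r_0)\subset O\qquad\text{and}\qquad B(x,30r)\subset\Omega_\delta .
\end{equation}

\smallskip\noindent\emph{Step 2: a test loop.}
Let $y$ be the vertex nearest to $x+(w-x)/10$, and let $\rho=\kappa r$. By Lemma~\ref{lem:apriori}(2) and (3), there is an absolute $\theta>0$ such that, with full-plane probability at least $c$, there are a $-$ circuit in $\ann(y;\theta\rho,2\theta\rho)$ and a $+$ circuit in $\ann(y;\rho/2,\rho)$. Consider the innermost $-$ circuit around $B(y,\theta\rho)$. If its cluster and the adjacent cells lie in $B(y,\rho)$, let $F$ be this cluster with its holes filled. The value of $F$ is determined by $\tau$ on $F$ and on the adjacent cells, all of which are $+$.

Let $t$ be a highest and $x'$ a lowest point of $F$. Put $\rho_1=\theta\rho/10$ and $B_1=B(t+2i\eta r,\eta r)$. Let $W$ be the component of $B(t,\rho_1)\setminus F$ that contains $B_1$, and let $u(F)$ be the average of $u(W,\cdot)$ over $B_1$. We take $\eta/\kappa$ so small that the error in Lemma~\ref{lem:locality}(1) for $\ann(t;3\eta r,\rho_1)$ is at most $\eps$.

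By the pigeonhole principle, there is a deterministic number $g_\delta=g_\delta(\eps,r)$ such that the event
\begin{equation}\label{eq:test}
F\text{ exists}\quad\text{and}\quad|u(F)-g_\delta|\le\eps
\end{equation}
has full-plane probability at least $c\eps$. By translation invariance, $g_\delta$ depends neither on $y$ nor on $z$. By Lemma~\ref{lem:apriori}(2), we can fix $\kappa\le1/100$ so that \eqref{eq:test} has probability at least $c\eps/2$ given $(O,\beta)$.

\smallskip\noindent\emph{Step 3: a corridor.}
Let $\Gamma$ be the following path. It goes straight from $x$ to the nearest point of the circle $\partial B(y,r/2)$, then along the shorter arc of this circle to the point below $x'$, and then vertically up to $x'$.

Given $(O,\beta,F)$, the law of $\tau$ in $O\setminus F$ is the model conditioned to be $+$ on all boundary cells. By Lemma~\ref{lem:annulus}, we can fix the ratio $\rho_2/\rho_1$ so that each of the following two events has probability at least $\frac12$: no $-$ path in $O\setminus F$ crosses $\ann(x;\rho_2,\rho_1/2)$, and none crosses $\ann(x';\rho_2,\rho_1/2)$.

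Let $s=\rho_2/100$, let $I$ be the set of points of $\frac s{10}\Z^2$ within distance $s/10$ of $\Gamma$, and let $R_I=\bigcup_{q\in I}B(q,2s)$. If $q\in I$ is at distance more than $\rho_2/2$ from $x$ and $x'$, then $B(q,8s)\subset O\setminus F$. For each such $q$ we require a $+$ circuit in $\ann(q;4s,5s)$. All these events are increasing, and their number is bounded in terms of $\eps$. When they all occur,
\begin{equation}\label{eq:small}
\parbox{0.8\textwidth}{every $-$ cluster in $O\setminus F$ that meets or is adjacent to $R_I$ lies within distance $\rho_1$ of $\Gamma$.}
\end{equation}
Finally, we require that $\beta[T_{10r},T_{7r}]\subset B(w,4r)$. Let $\mathcal S$ be the event that all these requirements and \eqref{eq:test} hold. By Lemmas~\ref{lem:fkg} and~\ref{lem:apriori}(3), on \eqref{eq:regular} we have
\begin{equation}\label{eq:success}
\IP(\mathcal S\mid O,\beta[0,T_{10r}])\ge p>0.
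\end{equation}

\smallskip\noindent\emph{Step 4: attaching the loop.}
Fix a possible value of $I$. Let $\mathcal E_I$ be the event that $\ann(q;s,1.01s)$ contains a $-$ circuit for every $q\in I$. Given $\tau$ outside $R_I$, this decreasing event has probability at least $p'>0$. By the FKG lattice condition, we can therefore couple $\tau$ with a configuration $\tau^I\le\tau$ that belongs to $\mathcal E_I$, agrees with $\tau$ outside $R_I$, and has density at most $1/p'$ with respect to the law of $\tau$. We do this for all $I$, independently of $\beta$.

On $\mathcal S$, take the set $I$ of Step 3 and let $O'=O(\tau^I)$. The circuits of $\mathcal E_I$ form a connected set. It meets the boundary $-$ cluster at $x$ and the outer cluster of $F$, so $O'\subset O\setminus F$. On the other hand, a $-$ path of $\tau^I$ can enter $O$ only through $R_I$. Let $N$ be the union of $F$ and the $\rho_1$-neighbourhood of $\Gamma$. By \eqref{eq:small}, $O'$ contains the component of $z$ in $O\setminus N$. Note that $N\subset B(x,2r)$. Writing $T'$ for the stopping times defined by $O'$, we obtain the following.
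\begin{enumerate}
\item[(a)] The path $\beta[0,T_{7r}]$ lies in $O'$, and $T'_{r_0}\le T_{r_0}\le T_{10r}\le T'_{7r}\le T_{7r}$. In particular, $I\subset B(\beta(T'_{7r}),20r)$.
\item[(b)] The disc $B_1$ can be reached from $w$ by a path of length $O(r)$ that stays at distance at least $\eta r$ from $\partial O'$. Such a path enters $B(y,r/2)$ through the part of the circle not used by $\Gamma$, and approaches $t$ from above. This determines our choice of $\Lambda$.
\item[(c)] The component of $O'\cap B(t,\rho_1)$ containing $B_1$ is $W$. Hence $|U_{O'}(B_1)-g_\delta|\le2\eps$.
\item[(d)] Let $B_0=B(\beta(T_{r_0}),r_0/2)$. It lies in the same component of $O\setminus B(x,3r)$ as of $O'\setminus B(x,3r)$. By Lemma~\ref{lem:locality}(1), $|U_{O'}(B_0)-U_O(B_0)|\le\eps$ once $r/r_0$ is small.
\end{enumerate}

Consequently, if $\mathcal S$ occurs and $|U_O(B_0)-g_\delta|>4\eps$, then $(\tau^I,\beta)$ is bad. By (a), the pair $(\tau^I,\beta)$ determines $I$ up to $C_\eps$ possibilities. Summing over $I$, and using the density bound and \eqref{eq:success}, we get
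\[
\IP\big(\text{\eqref{eq:regular} holds and }|U_O(B_0)-g_\delta|>4\eps\big)\le\frac{C_\eps}{pp'}\,\IP(\text{bad}).
\]
The right-hand side tends to zero by \eqref{eq:fatou}. By harmonicity, the mean of $U_O(B_0)$ over $\beta$ converges to $U(z)$. So whenever the limiting domain is nonempty, $U(z)$ is almost surely within $4\eps$ of a constant that does not depend on $z$. Since $\eps$ and the rational point $z$ are arbitrary, the theorem follows.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

We first list the results on local sets and random curves that we use.

\begin{enumerate}
\item[(F1)] Let $K$ be a local set such that $K\cup\partial D$ is connected, $K$ has upper Minkowski dimension less than $2$ on compact subsets of $D$, and $h_K\in\{-a,b\}$ off $K$, where $a+b\ge2\lambda$. Then $K\cup\partial D=\TV_{-a,b}$ \cite{ASW,Sep}.
\item[(F2)] If a local set $K'$ is obtained by continuing the exploration of a local set $K$, then $h_K$ is the conditional mean of $h_{K'}$. The function $h_K$ vanishes at points of $\partial D$ away from $K$. For a continuously growing family, $h_{K_t}(z)$ is a continuous local martingale with quadratic variation $\frac1{2\pi}\log(\CR(D,z)/\CR(D\setminus K_t,z))$ \cite{SS2,MS}.
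\item[(F3)] Let $\gamma$ be a curve with continuous Loewner driving function that meets the boundary in a set of harmonic measure zero. Let $M_t$ be the bounded harmonic function equal to $1$ and $-1$ on the two sides of $\gamma[0,t]$ and to $0$ on $\partial D$. If every $M_t(z)$ is a local martingale until $z$ is swallowed, then $\gamma$ is $\mathrm{SLE}_4(-1;-1)$. This curve is simple and has a unique coupling with $h$ in which $h_{\gamma[0,t]}=\lambda M_t$. In this coupling it is determined by $h$, and it is the zero level line \cite{MS,WW}.
\item[(F4)] Suppose that at every stopping time a random curve makes an unforced crossing of any given annulus of large fixed modulus with probability at most $\frac12$. Then its conformal images in the disc are tight, and converge along subsequences together with their continuous driving functions \cite{KS}. Suppose in addition that the domains are uniformly bounded and converge in the Carath\'eodory sense, and that the endpoints are close approximations, in the sense of \cite{Kar}, of prime ends with radial limits. Then the curves themselves converge to the image of the limit under the Riemann map \cite{Kar}. Such prime ends are dense and admit close approximations.
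\end{enumerate}

The arcs divide $\Omega_\delta$ into domains. Let $O_\delta(z)$ be the one containing $z$. All its boundary cells have the same sign, which we denote by $s_\delta(z)$. When $s_\delta(z)=1$, this is the domain $O$ of Section~\ref{sec:gap}.

\begin{lemma}\label{lem:chordal}
For every Gaussian sequence, the conclusions of Theorem~\ref{thm:free} hold after mapping the domains conformally to the disc. Moreover, $\lambda s_\delta(z)$ converges to the boundary value of the component of $D\setminus\TV_{-\lambda,\lambda}$ that contains $z$.
\end{lemma}

\begin{proof}
We work along a subsequence on which everything converges. The union of the arcs, with the signs $s_\delta$ and the functions $U_{O_\delta(z)}$, is an exploration. Let $K$ be its limit. The height vanishes on all faces along an arc, so the conditional mean of $H$ in $O_\delta(z)$ is $s_\delta(z)U_{O_\delta(z)}$. By Lemma~\ref{lem:local}, Lemma~\ref{lem:locality}(2), \eqref{eq:mean}, Theorem~\ref{thm:gap} and the symmetry of the two signs, $K$ is local and
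\[
h_K(z)=\lambda's(z),\qquad\text{where }\lambda'=\sqrt\pi g.
\]
By Lemma~\ref{lem:apriori}(3), $K$ has upper Minkowski dimension less than $2$ on compact sets. In particular, $h_K$ puts no mass on $K$ \cite{Sep}.

Given an initial segment of $\gamma^{a,b}_\delta$, the model in the slit domain is conditioned on $\tau=\pm1$ on the two sides of the segment. Consider a component of the intersection of the slit domain with an annulus, and suppose that it does not separate the tip from $b$. It touches only one of the two boundary arcs between these points, so it meets conditioned or fictitious cells of only one sign. The path cannot cross a barrier of this sign. Hence Lemma~\ref{lem:annulus} verifies the hypothesis of (F4). As for percolation in \cite{KS}, annuli below the lattice scale are handled by adding a thin collar to $\Omega_\delta$.

Let $\gamma$ be the limit curve, parametrized by capacity. By Lemma~\ref{lem:quad}, it almost surely avoids any given boundary point other than $a$ and $b$. So it meets the boundary in a set of harmonic measure zero.

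By Lemma~\ref{lem:local}, $K_t=\gamma[0,t]$ is local. By (F2), $h_{K_t}(z)$ is the conditional mean of $\lambda's(z)$. It is therefore bounded by $\lambda'$, and it vanishes on $\partial D\setminus K_t$. Map the slit domain to the half-plane, and let $z$ be close to an interior point of the $+$ side of the curve. A half-annulus of large modulus around this point has both its sides on the $+$ side of the discrete curve. By Lemma~\ref{lem:quad}, with conditional probability close to one it contains a $+$ barrier. Then $z$ is surrounded by a $+$ cluster that touches $\partial\Omega_\delta$, and $s_\delta(z)=1$. The same applies to the $-$ side. Thus
\[
h_{K_t}=\lambda'M_t .
\]

The quadratic variation in (F2) is not zero, so $\lambda'>0$. By (F3), $\gamma$ is $\mathrm{SLE}_4(-1;-1)$. For this curve, $\lambda M_t(z)$ also has the quadratic variation in (F2), and hence $\lambda'=\lambda$. Now (F3) shows that $\gamma$ is the level line of $h$, and (F1) identifies $K$. The limits do not depend on the subsequence.
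\end{proof}

\begin{lemma}\label{lem:loop}
For every Gaussian sequence, $\partial O_\delta(z)$ converges as a curve, jointly with $H$, to the loop of $\TV_{-\lambda,\lambda}$ around $z$.
\end{lemma}

\begin{proof}
Take a countable dense set of boundary points as in (F4). We may assume that all paths $\gamma^{a,b}_\delta$ between them converge almost surely, both in the disc and in the plane. Here $\gamma_\delta^{b,a}$ is the path with the two fictitious signs exchanged. We work in the disc until the last sentence of the proof.

We first show that every boundary point visited by $\gamma^{a,b}$ is a limit of boundary points visited by $\gamma^{a,b}_\delta$. Stop the path when it first comes within distance $\eps$ of a fixed closed interval inside the $+$ part of the boundary, and let $\zeta$ be the nearest point of the interval. Consider the quad whose ends are the segment from the tip to $\zeta$, and the crosscut on $\partial B(\zeta,\rho)$ that starts on the boundary between $\zeta$ and $b$. Its modulus is at least $c\log(\rho/\eps)$. One of its sides is unconditioned, and the other is on the $-$ side of the path. By Lemma~\ref{lem:quad}, with probability tending to one as $\eps\to0$, a $-$ barrier joins them. The path then visits the boundary within distance $\rho$ of $\zeta$. The $-$ part is symmetric, and the claim follows.

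The set $\TV_{-\lambda,\lambda}$ consists of simple arcs with both ends on the boundary, each of which separates two components of opposite values. Every loop is a Jordan curve that meets the boundary in a nowhere dense set with more than one point \cite{ASW,AS}. Let $\ell$ be the loop around $z$. Choose $a$ and $b$ in two different intervals of the complement of this set, and let $\alpha,\alpha'\subset\ell$ be the arcs spanning these intervals. The components on both sides of $\alpha$ touch both parts of the boundary between $a$ and $b$, and the same holds for $\alpha'$. So both $\gamma^{a,b}$ and $\gamma^{b,a}$ traverse $\alpha$ and $\alpha'$. Between these arcs they follow the two remaining parts of $\ell$, each of which touches only one part of the boundary.

By the claim, $\gamma^{a,b}_\delta$ contains discrete arcs $\alpha_\delta\to\alpha$ and $\alpha'_\delta\to\alpha'$ that separate $a$ from $b$, and no other such arc between them. Every discrete arc separating $a$ from $b$ is traversed by both $\gamma^{a,b}_\delta$ and $\gamma^{b,a}_\delta$. Hence the portions of these two paths between the midpoints of $\alpha_\delta$ and $\alpha'_\delta$ form the boundary of a single component of the complement of the arcs. They converge to the two halves of $\ell$, so this component is $O_\delta(z)$. The midpoints converge to interior points that the limit curves visit only once, so the same portions also converge in the plane.
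\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
The sequence given by $G_\delta$ is Gaussian, and by Rad\'o's theorem its Riemann maps converge uniformly on the closed disc. So the theorem follows from Lemma~\ref{lem:chordal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
The spins are now $\tau^\dagger=\cos\pi H$. Throughout this proof, cells, domains and $\omega$ refer to the dual lattice. Fix $z\in D$. We find $\ell^1_\delta(z)$ by the following procedure.

Reveal the $\omega$-cluster of the boundary, on which $H=0$, and let $\Omega'$ be the component of $z$ in its complement. By Lemma~\ref{lem:coupling}(3), $H-m$ is the height function of $\Omega'$ for some revealed $m=\pm\frac12$. Reveal the arcs of $\Omega'$, and let $O$ be the component containing $z$. The cells just outside $\Omega'$ belong to the $+$ cluster of the boundary. There are two cases, each of probability $\frac12$.
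\begin{itemize}
\item The boundary cells of $O$ are $-$. Then they have height $2m$, and $\partial O=\ell^1_\delta(z)$.
\item The boundary cells of $O$ are $+$. Then they have height $0$ and belong to the $+$ cluster of the boundary. We reveal their $\omega$-clusters, replace $\Omega'$ by the component of $z$ in the rest of $O$, and repeat.
\end{itemize}

The number of rounds is geometric. By Lemma~\ref{lem:apriori}(3), after any fixed number of rounds the inverse distance from $z$ to the revealed set is tight. By Corollary~\ref{cor:hered}, the domains $\Omega'$ of each round can be taken to form, almost surely, a Gaussian sequence. So Lemmas~\ref{lem:chordal} and~\ref{lem:loop} apply conditionally in each round. It follows that, along a subsequence, $\ell^1_\delta(z)$ converges as a curve to the boundary of the Carath\'eodory limit of its interior. In this limiting domain, $h$ is a GFF with constant boundary value
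\[
\sqrt\pi m+2m\lambda=\pm(1+\sqrt2)\lambda .
\]

The set $K^1_\delta$ is an exploration, so by Lemma~\ref{lem:local} any limit $K$ of it is a local set. It is connected, and it satisfies the dimension bound in (F1) by Lemma~\ref{lem:apriori}(3). Its complementary components are the limiting domains above, with $z$ ranging over the rational points. By (F1), $K=K^1$, and so $\ell_\delta^1(z)$ converges to $\ell^1(z)$.

Now take a loop of generation $n$, along which the height is $m$ and whose inner cells have height $m+s/2$. Repeat the procedure inside it, starting with the $\omega$-clusters of these cells. The next loop around $z$ either has height $m$ and inner cells of height $m-s/2$, or has height $m+s$ and inner cells of height $m+3s/2$. With $u=\sqrt\pi m$, its limiting boundary value is therefore one of the two values in \eqref{eq:children}. Apply Lemma~\ref{lem:local} to $K_\delta^{n+1}$, with the earlier generations included in $\Theta_\delta$, and then apply (F1) inside each loop of generation $n$. By induction, $K^{n+1}_\delta\to K^{n+1}$ and $\ell_\delta^{n+1}(z)\to\ell^{n+1}(z)$.

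All the limits are measurable functions of $h$. Hence the convergence holds jointly and along the full sequence.
\end{proof}

\end{document}
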